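\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T^2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large Integrable magnetic geodesic flows on 2-torus:\\[2pt]
all periodic solutions of the quasi-linear system}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}
\noindent{\sc Abstract.}
We describe all smooth magnetic geodesic flows on the 2-torus which have a
polynomial in momenta integral, of any degree, on one energy level. If there
is no linear integral, the least degree $m$ is $2$, $3$, $4$ or $6$. The flow
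then has $2m$ plane curves as a complete invariant, and is recovered from them
by explicit hodograph equations. The collections which occur form an open set
among those satisfying two explicit relations. For $m=2$ these are four closed
curves on cylinders, equimeasurable in pairs. In particular we find all
magnetic deformations with a quadratic integral of a smooth Liouville metric
depending on both variables. Agapov, Bialy and Mironov had constructed one such
deformation in the analytic case.
\end{quote}

\section{\large Introduction and main results}

Let the torus $\T=\R^2/L$ carry a metric $\Lambda(dx^2+dy^2)$ and a magnetic
form $\Omega\,dx\wedge dy$, both of class $C^\infty$. Put
$\rho=\sqrt\Lambda$. On the level $\{H=\frac12\}$ of
$H=(p_1^2+p_2^2)/2\Lambda$ we have $p=\rho(\cos\varphi,\sin\varphi)$, so a
polynomial in momenta becomes
\begin{equation}\label{F}
F=\sum_{k=-N}^Na_k(x,y)e^{ik\varphi},\qquad a_{-k}=\bar a_k,\quad a_N\not\equiv0 .
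\end{equation}
We call $F$ a \emph{polynomial integral} of degree $N\ge1$ if it is preserved
by the magnetic geodesic flow on this level, that is, if
\begin{equation}\label{main}
\rho(F_x\cos\varphi+F_y\sin\varphi)+(\rho_y\cos\varphi-\rho_x\sin\varphi-\Omega)F_\varphi=0 .
\end{equation}
This equation is unchanged by the \emph{rescaling}
$(\rho,\Omega)\mapsto(k\rho,k\Omega)$, $k>0$. It has two classical families of
solutions.

\begin{example}
$\Lambda=\Lambda(y)$, $\Omega=-u'(y)$, $F=\rho\cos\varphi+u(y)$. In suitable
coordinates every flow with a linear integral has this form
{\rm(}see \cite{Tai}{\rm)}.
\end{example}

\begin{example}
The Liouville metrics: $\Lambda=\Lambda_1(x)+\Lambda_2(y)$, $\Omega=0$,
$F=\frac12(\Lambda\cos2\varphi+\Lambda_2-\Lambda_1)$.
\end{example}

Bialy and Mironov \cite{BM} showed that \eqref{main} forces
\begin{equation}\label{field}
a_N=\mathrm{const}\cdot\rho^N,\qquad
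\Omega=(\Im\mathcal A)_x-(\Re\mathcal A)_y,\quad
\mathcal A=\frac{\rho\,a_{N-1}}{2Na_N},
\end{equation}
and that what remains is a semi-Hamiltonian system $A(U)U_x+B(U)U_y=0$ for
$2N$ real functions. The problem is to find its smooth periodic solutions.

For $N=2$, Agapov, Bialy and Mironov \cite{ABM} applied the
Cauchy--Kowalevskaya theorem to a symmetry of this system. They obtained a
curve of solutions with $\Omega\not\equiv0$ issuing from an analytic Liouville
metric. Taimanov \cite{Tai} lists these solutions, Example 1 and a
finite-parameter family from \cite{DGRW} as the known magnetic examples, and
points out that no analytical description of the first is available. Local
solutions were found by the hodograph method in \cite{APS}, and for geodesic
flows in \cite{PT}. Integrals on several energy levels are studied in
\cite{ABM,Tai,AV}.

Here we treat all periodic solutions for all $N$, without assuming analyticity,
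hyperbolicity or closeness to a known example. The first theorem gives their
structure.

\begin{theorem}\label{T1}
Suppose that the flow has a polynomial integral, and let $m$ be the least
degree of such an integral. Then $m\in\{1,2,3,4,6\}$, and each value occurs
with $\Omega\not\equiv0$. Unless $\Lambda$ is constant and $\Omega\equiv0$,
all polynomial integrals are polynomials in one integral $F$ of degree $m$.
If $m\ge2$, then after a rotation of the coordinates, a rescaling and an affine
change of $F$ the following holds.
\begin{itemize}
\item[\rm(a)] $F=(\Lambda/2)^{m/2}\cos m\varphi+{}$terms of lower degree.
\item[\rm(b)] Over every point of $\T$, $F$ has $2m$ distinct real critical
points $\varphi_0,\dots,\varphi_{2m-1}$. The range of
$r_j=(-1)^jF(\varphi_j)$ is $[b_j,1]$, where $b_{j+2}=b_j$ and $b_0+b_1>0$.
\item[\rm(c)] The $j$-th characteristics, i.e.\ the integral curves of
$(\cos\varphi_j,\sin\varphi_j)$, are all closed, and are homotopic to a
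closed straight line at the angle $\pi j/m$ to the $x$-axis.
\end{itemize}
\end{theorem}

A solution in this form will be called \emph{normalized}. In Section 2 we
consider collections $\Gamma=(\Gamma_0,\dots,\Gamma_{2m-1})$ of plane curves
$\Gamma_j(s)=(r_j(s),q_j(s))$. We call $\Gamma$ \emph{admissible} if it
satisfies the explicit relations \eqref{adm}. To such a $\Gamma$ we attach
$2m$ equations \eqref{hod} for $2m$ numbers $s_j$. They depend on $(x,y)$ and
contain no derivatives of the unknowns. We call $\Gamma$ \emph{regular} if
their solution $s=0$ at the origin extends smoothly over the torus. The main
result is the following.

\begin{theorem}\label{T2}
Let $m\in\{2,3,4,6\}$.
\begin{itemize}
\item[\rm(a)] Every normalized solution of least degree $m$ is given by the
formulas \eqref{hod}, \eqref{sol} for a regular admissible collection. This
collection is unique up to reparametrization of the curves.
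\item[\rm(b)] For every regular admissible collection these formulas define a
smooth metric and magnetic field on $\T$ with an integral of degree $m$. They
are analytic if the curves are. If no $r_j$ is constant, $m$ is the least degree.
\item[\rm(c)] An admissible collection which is sufficiently $C^1$-close to a
regular one is regular.
\end{itemize}
\end{theorem}

Thus near any solution the relations \eqref{adm} are the only constraints.
We do not determine the boundary of the open set of regular collections.

For $m=2$ the relations say that the four curves close up on cylinders and are
equimeasurable in pairs. This gives the following strengthening of the main
theorem of \cite{ABM}. Periodic functions $X_+,X_-$ are \emph{equimeasurable}
if $h(X_+)$ and $h(X_-)$ have the same mean for every continuous $h$. For
instance, $X_-$ may be a translate of $X_+$.

\begin{theorem}\label{T3}
In Example 2 let $\Lambda_1,\Lambda_2$ be smooth, periodic and non-constant,
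and normalized by $\max\Lambda_1=\max\Lambda_2=1$. Let $X_\pm(x)$ and
$Y_\pm(y)$ be two equimeasurable pairs of smooth functions, sufficiently
$C^1$-close to $\Lambda_1$ and $\Lambda_2$ respectively, with the same periods
and maxima.

Then the graphs of these functions form a regular collection, and so define a
metric and a magnetic field with a quadratic integral on $\{H=\frac12\}$. If
$X_+=X_-$ and $Y_+=Y_-$, we get the Liouville metric with $\Lambda=X_++Y_+$
and $\Omega\equiv0$. In every other case $\Omega\not\equiv0$ and the metric is
not Liouville. Every smooth periodic solution $(\Lambda,F)$ of degree two which
is sufficiently $C^1$-close to the initial one comes, after normalization,
from exactly one such quadruple.
\end{theorem}

The proofs use complex values of $\varphi$. The compact complex level surfaces
of $F$ are parametrized by a disc, and their periods are univalent functions
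on it. Every caustic of the flow produces a reflection symmetry of the disc,
and these reflections generate a crystallographic group. The curves $\Gamma_j$
record the singularities of the action function on the boundary of the disc,
and Cauchy's formula recovers the action from them.

Several ingredients come from earlier work. Critical values of $F$ as Riemann
invariants, and level surfaces as conservation laws, are taken from \cite{BM}.
For geodesic flows, singular projections of invariant tori were studied in
\cite{B}, and constancy of complex Riemann invariants was used in \cite{BMq}.
The complex structure in Lemma \ref{crit} is that of the transport twistor
space of Bohr and Paternain, see \cite{BP}. Slit maps were brought into the
theory of hydrodynamic type systems by Gibbons and Tsarev \cite{GT}; for the
radial case see \cite{TTZ}. The equations \eqref{hod} are an instance of
Tsarev's generalized hodograph method \cite{Ts}, in the form given to it by
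Krichever \cite{Kr}.

\section{\large The semi-Hamiltonian system and its hodograph equations}

We write $z=x+iy$ and identify $\R^2$ with $\C$. The Euclidean product
$\ip{\cdot}{\cdot}$ is extended bilinearly to $\C^2$. Put
$$
\theta=\rho(\cos\varphi\,dx+\sin\varphi\,dy),\quad
\beta=\cos\varphi\,dy-\sin\varphi\,dx,\quad
\omega=d\theta+\Omega\,dx\wedge dy .
$$
Then \eqref{main} reads $\omega\wedge dF=0$, so $\omega$ vanishes on the level
surfaces of $F$. If $\varphi_j(z)$ is a simple critical point of
$F(z,\cdot)$, the differential of the critical value is a multiple of
$\beta_j=\beta|_{\varphi=\varphi_j}$.

Fix $m\ge2$, take indices modulo $2m$, and put
$$
\psi_j=\pi j/m,\qquad e_j=(\cos\psi_j,\sin\psi_j),\qquad n_j=(-\sin\psi_j,\cos\psi_j).
$$

\medskip\noindent\emph{The polynomial with given critical values.}
Let $r=(r_j)$ satisfy $r_j\le1$ and $r_j+r_{j+1}>0$. Write $r_j=\cos mt_j$ with
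$0\le t_j<\pi/m$. Let $\D$ be the unit disc with coordinate $\zeta=e^{i\psi}$.
The boundary arcs $|\psi-\psi_j|<t_j$ have disjoint closures. Fold each of them
by gluing $\psi_j+t$ to $\psi_j-t$. The result is a simply connected Riemann
surface with free boundary arcs, hence a disc. Its uniformization is a
univalent map $W_r$ of $\D$ onto $\D$ minus slits, uniquely fixed by
$W_r(0)=0$, $W_r'(0)>0$.

Write $W_r(e^{i\psi})=e^{i\Phi_r(\psi)}$, and extend $\Phi_r$ by reflection to
the complement of the segments $|\psi-\psi_j|\le t_j$ in $\C/2\pi\mathbb Z$.
Put $\rho_r=\sqrt2\,W_r'(0)$. The function $\cos m\psi$ respects the gluing and
is real on the boundary. Hence there is a real trigonometric polynomial $F_r$
with
$$
F_r(\Phi_r(\psi))=\cos m\psi,\qquad F_r(\varphi)=(\rho_r^2/2)^{m/2}\cos m\varphi+\dots
$$
Its critical points are the $2m$ distinct real points
$\varphi_j=\Phi_r(\psi_j\pm t_j)$, and $F_r(\varphi_j)=(-1)^jr_j$. Moreover
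\begin{equation}\label{asym}
\rho_r(\cos\Phi_r,\sin\Phi_r)=\sqrt2(\cos\psi,\sin\psi)+O(1),\qquad\Im\psi\to\pm\infty,
\end{equation}
with a remainder holomorphic in $e^{\pm i\psi}$.

If $r^{(n)}\to r$, any limit of the bounded sequence $F_{r^{(n)}}$ has $2m$
distinct extrema and hence degree $m$. The corresponding maps then converge to
one with the gluing prescribed by $r$. So $F_r$ is continuous in $r$. It is
analytic in $r$, because the critical values are local coordinates on the space
of such polynomials \cite[\S3]{BM}.

\medskip\noindent\emph{Admissible collections.}
Suppose that each line $\R e_j$ contains a non-zero vector of $L$, so that
$\ip{n_j}{L}=d_j\mathbb Z$ with $d_j>0$. A \emph{collection} consists of $2m$
smooth curves $\Gamma_j(s)=(r_j(s),q_j(s))$, $s\in\R$, such that
$$
r_j(s+d_j)=r_j(s),\qquad \max r_j=1,\qquad b_j+b_{j+1}>0,\qquad q_j(0)=0,
$$
where $b_j=\min r_j$. Reparametrizations must fix $0$ and commute with the
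shift by $d_j$. Closeness of collections means $C^1$-closeness on compact
intervals, $L$ being fixed.

Write $b_j=\cos m\alpha_j$ with $0\le\alpha_j<\pi/m$. Let $C_j$ be the
positively oriented loop around the segment $[\psi_j-\alpha_j,\psi_j+\alpha_j]$
on which $\cos m(\psi-\psi_j)$ runs twice along the boundary of the
$\varepsilon$-neighbourhood of $[b_j,1]$. For small $\varepsilon$ these loops
are disjoint. For a number $c\in[b_j,1]$ put
$$
\xi_j(c,\psi)=\sqrt{c-\cos m(\psi-\psi_j)} .
$$
We take the branch which is holomorphic around the segment and positive to its
right. On the upper side of the segment $\Im\xi_j\ge0$. Choose $s_j^0$ with
$r_j(s_j^0)=1$ and define
\begin{align}
k_j(c)&=\frac1{d_j}\int_{s_j^0}^{s_j^0+d_j}\sqrt{\max(c-r_j(s),0)}\;dq_j(s),\qquad -1\le c\le1,\notag\\
\Pi(\psi)&=\sqrt2(\cos\psi,\sin\psi)+\sum_j\frac{n_j}{2\pi}\int_{-\pi/m}^{\pi/m}
k_j(\cos mt)\cot\frac{\psi_j+t-\psi}2\,dt,\label{Pi}\\
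T_j(c)&=\frac1{2\pi i}\oint_{C_j}\ip{\Pi(\psi)}{n_j}\,\frac{d_\psi\xi_j(c,\psi)}{\xi_j(c,\psi)^2}.\notag
\end{align}
The collection is \emph{admissible} if for all $j$
\begin{equation}\label{adm}
k_{j+2}=k_j,\qquad q_j(s+d_j)=q_j(s)+d_jT_j(r_j(s)).
\end{equation}
The second relation makes the choice of $s_j^0$ irrelevant.

\medskip\noindent\emph{The hodograph equations.} Put
$$
Q_j(s,\psi)=\int_0^s\xi_j(r_j(s'),\psi)\,dq_j(s').
$$
For $s=(s_j)\in\R^{2m}$ let $r=(r_j(s_j))$, and let $\varphi_k$ be the critical
points of $F_r$. The equations are $E_k(z,s)=0$, $k=0,\dots,2m-1$, where
\begin{equation}\label{hod}
E_k=\rho_r(y\cos\varphi_k-x\sin\varphi_k)-\frac1{8\pi i}\sum_j\oint_{C_j}
\frac{Q_j(s_j,\psi)\,\Phi_r'(\psi)\,d\psi}{\sin^2\frac12(\Phi_r(\psi)-\varphi_k)} .
\end{equation}
The $E_k$ are real, do not depend on $\varepsilon$, and vanish at $z=0$, $s=0$.
An admissible collection is \emph{regular} if the equations have a smooth
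solution $s(z)$ on $\R^2$ with
\begin{equation}\label{equiv}
s(0)=0,\qquad s_j(z+v)=s_j(z)+\ip{n_j}{v}\quad(v\in L).
\end{equation}
Then $r(z)=(r_j(s_j(z)))$ is periodic. We put
\begin{equation}\label{sol}
F(z,\cdot)=F_{r(z)},\qquad\Lambda(z)=\rho_{r(z)}^2,
\end{equation}
and the magnetic field is given by \eqref{field}.

\section{\large The proof of Theorem 1}

In this section we prove everything except part (c) and the occurrence of the
five degrees, which are obtained in Section 4.

Let $F$ be any polynomial integral, of degree $N$. Put $w=e^{i\varphi}$ and
regard $F$ as a function on $\T\times\C^*$, where \eqref{main} still holds. Let
$\D^*=\D\setminus\{0\}$. By the Sard--Federer theorem \cite[3.4.3]{Fe}, a
$C^\infty$ map sends the set where its differential vanishes to a set of
Hausdorff dimension zero. So $Z=F(\{dF=0\})$ is a compact set of dimension
zero.

\begin{lemma}\label{crit}
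{\rm(a)} If $F_\varphi=0$ at a point with $|w|\ne1$, then $dF=0$ there. Near
this point $F-\mathrm{const}$ is the product of a power of $w-w(z)$, with
$w(z)$ smooth, and a non-vanishing function.

{\rm(b)} If $F_\varphi=0$ and $dF\neq0$ at a point with $|w|=1$, then
$F_{\varphi\varphi}\ne0$ there.
\end{lemma}

\begin{proof}
(a) By symmetry we may work on $\T\times\D^*$. There $\omega$ is closed,
$\omega\wedge\omega=0$ and $\omega\wedge\bar\omega\ne0$. So there is an almost
complex structure whose $(1,0)$-forms are the $\eta$ with
$\eta\wedge\omega=0$. Both $dF$ and $2i\beta=w^{-1}dz-w\,d\bar z$ are of this
type.

Let $c\notin\R\cup Z$. The level $M=\{F=c\}\subset\T\times\D^*$ is a compact
Riemann surface, and $\omega/dF$ is a closed $(1,0)$-form on it without zeros.
Hence its components are tori. In a holomorphic coordinate $u$ on $M$ we have
$z_{\bar u}=w^2\overline{z_u}$, so the projection $M\to\T$ is quasiregular. By
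Stoilow's theorem it is a branched covering, and by the Riemann--Hurwitz
formula it is unbranched. A multiple root of $F(z,\cdot)=c$ would therefore
stay multiple for all nearby $z$. Then an open part of $M$ would be tangent to
the fibres, which is impossible. Thus $F_\varphi\ne0$ on $M$.

Suppose now that $F_\varphi=0$ and $dF\ne0$ at $(z_0,w_0)$. By \eqref{main},
$w_0^2F_z+F_{\bar z}=0$, so the differential of $F$ in $(x,y)$ is invertible.
Arbitrarily near $z_0$ there is an open set over which the critical points have
constant multiplicities, and so are smooth functions of $z$. The critical value
at one of them near $w_0$ is a local diffeomorphism. It therefore takes a value
outside $\R\cup Z$, a contradiction.

So all critical values of $F(z,\cdot)$ at points near $w_0$ lie in the totally
disconnected set $Z$. By continuity they equal $c=F(z_0,w_0)$. If $w_0$ is a
$k$-fold root of $F-c$, then all $k-1$ nearby critical points are among the $k$
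nearby roots. This is possible only if these roots coincide, which gives the
factorization.

(b) Suppose that $F_{\varphi\varphi}=0$ at such a point $(z_0,\varphi_0)$. By
\eqref{main} and its $\varphi$-derivative, $F_\varphi$ has a non-zero derivative
in the direction $e^{i\varphi_0}$. So over $z_0+te^{i\varphi_0}$ we have
$F_\varphi=at+b(\varphi-\varphi_0)^k+\dots$ with $ab\ne0$ and $k\ge2$. For small
$t$ of a suitable sign this function has non-real zeros near $\varphi_0$. By
(a), $dF=0$ at them, and hence at $(z_0,\varphi_0)$, a contradiction.
\end{proof}

By (a), the equation $dw=-(F_xdx+F_ydy)/F_w$ defines a smooth flat connection
on $\T\times\D$, holomorphic in $w$, for which $w=0$ is a leaf. Let
$G_z\subset\D$ consist of those $w$ for which the leaf through $(z,w)$ is the
graph of a map $\T\to\D$.

\begin{lemma}\label{slit}
The set $G_z$ is a simply connected domain containing all points of $\D$ where
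$F$ is not real. Let $W_z:\D\to G_z$ be the Riemann map with $W_z(0)=0$,
$W_z'(0)>0$. Then $z\mapsto W_z(\zeta)$ is a leaf, $\lambda=\rho/W_z'(0)$ is
constant, and
$$F(z,W_z(\zeta))=P(\zeta)$$
for a real trigonometric polynomial $P$ of degree $N$. The map $W$ extends
continuously to $\T\times\overline\D$, and is the same for all polynomial
integrals of the flow.
\end{lemma}

\begin{proof}
Parallel transport along every path is defined near $w=0$ and on
$\{\Im F\ne0\}$, since these leaves stay in compact subsets of $\D$. It
preserves the coordinate $F^{-1/N}=\mathrm{const}\cdot w/\rho+O(w^2)$, so the
monodromy is trivial near $0$. By the maximum principle every component of
$\{\Im F(z,\cdot)\ne0\}$ accumulates at $0$, so the monodromy is trivial there
too.

Thus $G_z$ contains a connected dense set, and the monodromy is trivial
wherever it is defined. It follows that $G_z$ is open and connected. If a
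Jordan curve lies in $G_z$, then by the maximum principle the transport of its
interior stays in a compact subset of $\D$. So $G_z$ is simply connected.

Transport identifies the domains $G_z$, and its derivative at $0$ is the ratio
of the values of $\rho$. This gives the statements about leaves and $\lambda$,
and shows that $P$ does not depend on $z$. Since $F$ is real on
$\partial G_z$, the reflection principle shows that $P$ is a trigonometric
polynomial. A continuous root of a monic polynomial with Lipschitz coefficients
is uniformly H\"older, so $W$ extends to $|\zeta|=1$.

If $\tilde F$ is another polynomial integral and $\zeta\in\D^*$, then
$h(z)=\tilde F(z,W_z(\zeta))$ satisfies $W^2h_z+h_{\bar z}=0$. Since
$\int_{\T}(|h_z|^2-|h_{\bar z}|^2)\,dx\,dy=0$, it is constant. So $F$ and
$\tilde F$ define the same graphs.
\end{proof}

For $0<|\zeta|\le1$ put
$$
\theta_\zeta=\frac\rho2\Big(\frac{dz}{W_z(\zeta)}+W_z(\zeta)\,d\bar z\Big),\qquad
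U_\zeta=\{z\in\T:|W_z(\zeta)|<1\}.
$$
If $|\zeta|=1$, then $U_\zeta\neq\T$. Otherwise $z\mapsto W_z(\zeta)$ would be a
leaf, whereas $W_z(\zeta)\notin G_z$.

Since $\omega$ vanishes on leaves, $d\theta_\zeta=-\Omega\,dx\wedge dy$. So
$\Omega\,dx\wedge dy=dA$ for a real form $A$ on $\T$, and $\theta_\zeta+A$ is
closed. Define $I(\zeta)\in\C^2$ by
$$
\int_z^{z+v}(\theta_\zeta+A)=\ip{I(\zeta)}{v},\qquad v\in L .
$$
This function is holomorphic in $\D^*$ and continuous up to $\partial\D$. For
$e=(\cos\gamma,\sin\gamma)$,
\begin{equation}\label{pole}
J_e(\zeta):=\ip{I(\zeta)}{e}=\frac{\lambda e^{i\gamma}}{2\zeta}+O(1),\qquad\zeta\to0 .
\end{equation}

\begin{lemma}\label{mono}
Let $0<|\zeta_1|,|\zeta_2|\le1$. Suppose that $J_e(\zeta_1)=J_e(\zeta_2)$ for
some $e$, or that $\Im I(\zeta_1)=\Im I(\zeta_2)$. Then
$U_{\zeta_1}=U_{\zeta_2}$, and $W_z(\zeta_1)=W_z(\zeta_2)$ on this set. In
particular $\zeta_1=\zeta_2$ if $|\zeta_1|<1$.
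\end{lemma}

\begin{proof}
Put $w_i=W_z(\zeta_i)$. The closed form
$$\eta=\theta_{\zeta_1}-\theta_{\zeta_2}=\frac\rho2(w_1-w_2)\Big(d\bar z-\frac{dz}{w_1w_2}\Big)$$
has cohomology class $p=I(\zeta_1)-I(\zeta_2)$. Integrating
$\eta\wedge\bar\eta$ gives
\begin{equation}\label{area}
\int_{\T}\rho^2|w_1-w_2|^2\big(|w_1w_2|^{-2}-1\big)\,dx\,dy=\mathrm{const}\cdot\det(\Re p,\Im p).
\end{equation}
Under either hypothesis the right side vanishes, while the integrand is
non-negative.
\end{proof}

Add the critical values of $P$ to $Z$, and call $\zeta\in\partial\D$
\emph{generic} if $P(\zeta)\notin Z$. Generic points form an open dense set.

\begin{lemma}\label{caustic}
If $\zeta$ is generic and $U_\zeta\ne\emptyset$, then $U_\zeta$ is a finite
union of smoothly bounded annuli, all homotopic to one closed straight line.
The direction $\ell(\zeta)\subset\R^2$ of this line is orthogonal to
$\Im I(\zeta)$.
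\end{lemma}

\begin{proof}
Let $c=P(\zeta)$. A simple root of $F=c$ on the unit circle stays on the
circle. So over a point of $\partial U_\zeta$ the root $W_z(\zeta)$ is multiple.
By Lemma \ref{crit}(b), near this point
\begin{equation}\label{fold}
F=h(z)+\epsilon\xi^2,\qquad dh\neq0,\quad\epsilon=\pm1,
\end{equation}
where $\xi(z,\varphi)$ is holomorphic in $\varphi$, real for real $\varphi$, and
$\xi_\varphi>0$. Thus $U_\zeta$ is locally one side of the curve $h=c$. By
\eqref{main} this curve is tangent to the vector $W_z(\zeta)$.

These vectors form a continuous field on $\T$ without zeros. Hence no boundary
curve is contractible, and all components of $U_\zeta$ are annuli. Disjoint
non-contractible simple curves on a torus are parallel. The last claim holds
because $\Im\theta_\zeta=0$ outside $U_\zeta$.
\end{proof}

Let $\mathcal L$ be the set of all the lines $\ell(\zeta)$, and let
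$\sigma_\ell$ be the reflection of the $\zeta$-plane in $\ell$. The next lemma is
the main step.

\begin{lemma}\label{refl}
If $\ell=\R e\in\mathcal L$, then $P\circ\sigma_\ell=\overline P$ and
$J_e\circ\sigma_\ell=\overline{J_e}$.
\end{lemma}

\begin{proof}
Write $J=J_e$. For $\zeta\in\D^*$ let $\sigma\zeta$ be the point of $\D^*$ with
$P(\sigma\zeta)=\overline{P(\zeta)}$ and $J(\sigma\zeta)=\overline{J(\zeta)}$,
if there is one. It is unique by Lemma \ref{mono}.

\emph{Step 1: $\sigma$ is defined on an open set.} Let $\ell=\ell(\zeta_0)$,
$c_0=P(\zeta_0)$, and let $\gamma_0$ be a boundary curve of $U_{\zeta_0}$. The
form \eqref{fold} is valid along all of $\gamma_0$. For small constant $\xi$ let
$g(\xi)$ be the integral of $\theta+A$ over the lift of $\gamma_0$ with this
value of $\xi$. The function $g$ is holomorphic, and real for real $\xi$.

For real $\xi$ the lifts $\pm\xi$ bound an annulus in the level
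$F=c_0+\epsilon\xi^2$, on which $\omega=0$. So $g$ is even, that is, it is a real
analytic function of $c=c_0+\epsilon\xi^2$. For non-real $c$ near $c_0$ the lift
with $\Im\xi>0$ lies in a leaf $\zeta(c)\in\D^*$, and $J(\zeta(c))$ is a fixed
real multiple of $g$. Hence $\sigma\zeta(c)=\zeta(\bar c)$.

\emph{Step 2: $\sigma$ is defined near $0$ and on
$D^\circ=\{\zeta\in\D^*:\Im P\ne0\}$.} The map $P:D^\circ\to\C\setminus\R$ is
proper. So if $\sigma$ is defined on an open subset of a component of
$D^\circ$, it continues to the whole component as a branch of
$P^{-1}\circ\overline P$, and the identity for $J$ persists. Every component
accumulates at $0$, where $J^{-1}\circ\overline J$ is an antiholomorphic germ by
\eqref{pole}. By Step 1 and the identity theorem this germ transforms $P$ into
$\overline P$. So $\sigma$ is defined near $0$, and then on all components.

\emph{Step 3: $\sigma$ extends across $\zeta\in\D^*$ if
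$c=P(\zeta)\in\R\setminus Z$.} On each side of the arc $\Im P=0$ through
$\zeta$, the map $\sigma$ is a regular branch of $P^{-1}\circ\overline P$. Let
$\zeta_\pm\in\overline\D$ be the two limits at $\zeta$. We must show that they
agree. We have $J(\zeta_\pm)=\overline{J(\zeta)}$. If this number is real, or if
one of $\zeta_\pm$ lies in $\D$, they agree by Lemma \ref{mono}.

In the remaining case suppose that $\zeta_+\ne\zeta_-$. Both points are
generic. By Lemma \ref{mono} they have the same set $U$, and the functions
$w_\pm=W_z(\zeta_\pm)$ agree on it. Since $J(\zeta_\pm)\notin\R$, we have
$U\ne\emptyset$ and $\ell(\zeta_\pm)\ne\ell$. The vector $I(\zeta_+)-I(\zeta_-)$
annihilates both of these lines, so it is zero.

Just outside $\overline U$ the roots $w_\pm$ are simple, and there
$w_+\ne w_-$. Otherwise $W_z$ would map half-neighbourhoods of both $\zeta_\pm$
onto half-neighbourhoods of one point of $\partial\D$, contrary to univalence.
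Put $w=W_z((1-t)\zeta_+)$ with small $t>0$. Apply \eqref{area} to the pairs
$\zeta_\pm,(1-t)\zeta_+$ and subtract. We get
$$
\int_{\T\setminus U}\rho^2|w_--w|^2(|w|^{-2}-1)\,dx\,dy=
\int_{\T\setminus U}\rho^2|w_+-w|^2(|w|^{-2}-1)\,dx\,dy .
$$
By Schwarz's lemma $|w|\le1-t$, so the left side is at least a positive
multiple of $t$. The roots of $F=c$ are at most double, so
$|w_+-w|=O(\sqrt t)$ uniformly in $z$. Since $1-|w|\le|w_+-w|$ outside $U$, the
right side is $O(t^{3/2})$. This is a contradiction.

\emph{Step 4.} The set $P^{-1}(Z)$ is closed and has zero length, so it is
removable for bounded holomorphic functions. Thus $\sigma$ is an
antiholomorphic map $\D\to\D$. By \eqref{pole},
$\sigma\zeta=e^{2i\gamma}\bar\zeta+O(|\zeta|^2)$. Schwarz's lemma now gives
$\sigma=\sigma_\ell$.
\end{proof}

The group $\mathcal G$ generated by the $\sigma_\ell$ preserves $P$ on the
circle. Hence $\mathcal G$ and $\mathcal L$ are finite.

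\begin{lemma}\label{glue}
Let $\zeta$ be generic and $z\in U_\zeta$. Then $W_z$ takes the value
$W_z(\zeta)$ at exactly two points, $\zeta$ and $\sigma_{\ell(\zeta)}\zeta$, and
$\Im I$ is the same at both. On a small arc around $\zeta$, the line $\ell$ is
constant and $\Im I$ is injective.
\end{lemma}

\begin{proof}
Let $\ell(\zeta)=\R e$ and $\sigma=\sigma_{\ell(\zeta)}$. The number $J_e(\zeta)$
is real, so $J_e(\sigma\zeta)=J_e(\zeta)$. Lemma \ref{mono} gives
$W_z(\sigma\zeta)=W_z(\zeta)$ and $\Im\theta_{\sigma\zeta}=\Im\theta_\zeta$. Also
$\sigma\zeta\ne\zeta$, since the fixed points of $\sigma$ on the circle are
critical for $P$.

Near any preimage of $W_z(\zeta)$ the map $W_z=F^{-1}\circ P$ is biholomorphic,
and sends $\D$ to one side of the arc $\Im F=0$. So there is no third preimage,
and points near $\zeta$ are paired with points near $\sigma\zeta$. As
$\mathcal L$ is finite, $\ell$ is locally constant. Since $W_z$ is injective
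near $\zeta$, so is $\Im I$, by Lemma \ref{mono}.
\end{proof}

\noindent\emph{The integral of least degree.}
If $\mathcal L$ is empty, then $|W_z|=1$ on the circle and $W_z$ is the identity.
In this case $\rho$ is constant, $\Omega=0$, and $F$ has constant coefficients.

Otherwise $\mathcal G$ has $m\ge1$ mirrors. Rotate the coordinates so that they
are the lines $\R e_j$, and rescale so that $\lambda=\sqrt2$. Transfer the
$\mathcal G$-invariant function $\frac12(\zeta^m+\zeta^{-m})$ to $G_z$ by $W_z$.
By Lemma \ref{glue} it extends holomorphically across the points of
$\D\setminus G_z$ where $F\notin Z$, and the remaining points are removable. Its
imaginary part tends to zero on $\partial\D$. So it is a real trigonometric
polynomial of degree $m$. Its coefficients are Laurent coefficients at $w=0$,
hence smooth in $z$. It is constant on leaves, so it is an integral.

For any polynomial integral the corresponding $P$ takes equal values at paired
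points. By Lemma \ref{glue} it is $\mathcal G$-invariant on the circle, and so it
is a polynomial in $\cos m\psi$. Thus $m$ is the least degree, and the integral
just constructed generates all others. From now on $F$ denotes this integral,
and $m\ge2$.

\medskip\noindent\emph{The possible degrees.}
Call a component $K$ of $\{\zeta\in\partial\D:\Im I\ne0\}$ a \emph{gap}. By
Lemma \ref{caustic} and continuity, $\Im I(\partial\D)$ lies in the finite union
of the lines $\ell^\perp$, $\ell\in\mathcal L$. So $\Im I(K)$ lies in one ray, and
$\ell(\zeta)$ is the same line $\ell_K$ for all generic $\zeta\in K$. By Lemma
\ref{glue} every line of $\mathcal L$ belongs to some gap. In particular there
are gaps with different lines.

By Lemma \ref{glue} and continuity, $\sigma_{\ell_K}K$ is a gap. Since $\Im I$
vanishes at the ends of $K$, some generic point of $K$ shares its value of
$\Im I$ with another point of $K$. By Lemmas \ref{mono} and \ref{glue} these two
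points are exchanged by $\sigma_{\ell_K}$. Hence $\sigma_{\ell_K}K=K$, and the
midpoint of $K$ lies on $\ell_K$.

Let $\ell=\R e\in\mathcal L$. The gaps with $\ell_K\ne\ell$ are the components of
$\{\Im J_e\ne0\}$ on the circle, and $\sigma_\ell$ permutes them by Lemma
\ref{refl}. So $\mathcal G$ permutes all the gaps, and therefore preserves
$\mathcal L$. Every reflection in $\mathcal G$ is conjugate to a generator. Hence
all $m$ mirrors belong to $\mathcal L$, and are rational with respect to $L$. For
$m\ge4$ the cross-ratio $4\cos^2(\pi/m)$ of four consecutive mirrors must be
rational. This leaves $m=4$ and $m=6$.

\medskip\noindent\emph{The slits.}
The gaps are arcs $K_j=\{|\psi-\psi_j|<\alpha_j\}$ with $\alpha_{j+2}=\alpha_j$
and $\alpha_0+\alpha_1\le\pi/m$. One of $\alpha_0,\alpha_1$ may vanish, but only
for $m=3$. Let $O_z=\{\zeta\in\partial\D:|W_z(\zeta)|<1\}$. This open set is not
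the whole circle, since $G_z$ is dense in $\D$. By Lemma \ref{glue}, generic
points of gaps are dense in it.

Let $\zeta\in K_j\cap O_z$ be generic, and let $\zeta'$ be its mirror image in
$K_j$. The radii to $\zeta$ and $\zeta'$ are mapped by $W_z$ to a Jordan curve in
$\D$, and one of the two sectors is mapped inside this curve. So exactly one of
the two closed arcs with ends $\zeta,\zeta'$ lies in $O_z$. By continuity it is
the same arc for all $z$ in one annulus of $U_\zeta$. Then $\ell=\R e_j$ at all
generic points of this arc. So it cannot contain all the other gaps, and it is
the arc inside $K_j$.

Thus $O_z\cap K_j$ is an arc $|\psi-\psi_j|<t_j(z)$, which $W_z$ folds in two.
Outside the closures of these arcs $|W_z|=1$, and $\arg W_z$ increases strictly.
Hence the increment $\delta_j(z)$ of $\arg W_z$ along $K_j$ vanishes if and only
if $t_j(z)=\alpha_j$. This increment is continuous in $z$.

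\begin{lemma}\label{sep}
$\alpha_0+\alpha_1<\pi/m$.
\end{lemma}

\begin{proof}
Otherwise the closed gaps cover the circle, and two gaps $K_i,K_j$ with
different lines have a common end $\zeta_*$. By Lemma \ref{mono} all ends of gaps
have the same set $U$. It is empty, since $z\in U$ would give
$O_z=\partial\D$.

So at each end $\zeta$, the form $\theta_\zeta+A$ is locally the differential of a
$C^1$ solution of the Hamilton--Jacobi equation for $|p-A|^2/2\Lambda$. By a
theorem of Fathi \cite{Fa}, for a Tonelli Hamiltonian such a differential is
locally Lipschitz, and its graph is invariant under the flow.

For generic $\zeta\in K_i$ and $\zeta'\in K_j$ the sets $U_\zeta$ and
$U_{\zeta'}$ intersect, as their annuli are not parallel. Letting
$\zeta,\zeta'\to\zeta_*$, we find a point $z_*$ where $\delta_i=\delta_j=0$. The
invariant graphs belonging to the ends of $K_i$ and $K_j$ meet over $z_*$, and so
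contain a common trajectory. Along it $\delta_i,\delta_j\in2\pi\mathbb Z$, and
therefore $\delta_i=\delta_j=0$.

Hence the trajectory stays in $U_\zeta\cap U_{\zeta'}$. Its lift to $\R^2$ lies
in two non-parallel strips and is bounded. But it is an orbit of the Lipschitz
unit vector field $W_z(\zeta_*)$. This contradicts the Poincar\'e--Bendixson
theorem.
\end{proof}

The folded arcs therefore have disjoint closures, and $W_z$ uniformizes the
glued surface of Section 2. So $W_z=W_{r(z)}$ with $r_j(z)=\cos mt_j(z)$, and
\eqref{sol} holds. The functions $r_j$ are smooth, being critical values at
simple critical points. The range of $t_j$ is $[0,\alpha_j]$, because
$U_\zeta\neq\T$ on the circle and $U_\zeta\ne\emptyset$ on the gaps. This proves
(a) and (b).

\section{\large The proof of Theorem 2}

Fix $j$ and $r_j\in[b_j,1]$. The function $\xi=\xi_j(r_j,\psi)$ maps $C_j$ onto a
Jordan curve around $0$. A function $f$ holomorphic near $C_j$ splits as
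$f^++f^-$, where $f^+$ is holomorphic in $\xi$ inside this curve, and $f^-$ is
holomorphic outside it and vanishes at infinity. Put
$$
\mu(f)=\frac1{2\pi i}\oint_{C_j}f\,\frac{d\xi}{\xi^2}=f^+_\xi(0).
$$
We shall use four properties of this splitting.

(i) Let $V_j$ be the domain bounded by $\Phi_r(C_j)$. On it $F_r$ has degree two,
with the single critical point $\varphi_j$. So $\xi=\sqrt{r_j-(-1)^jF_r}$ is a
conformal coordinate on $V_j$. Thus $f^-=0$ means that $f$ extends
holomorphically to $V_j$ as a function of $\varphi=\Phi_r(\psi)$. In that case
$\mu(f)=\kappa_jf_\varphi(\varphi_j)$, where $\kappa_j=\varphi_\xi(0)>0$.

(ii) If $f$ is holomorphic inside $C_j$ and even in $\psi-\psi_j$, then it is a
holomorphic function of $\xi^2$. So $f^-=0$ and $\mu(f)=0$.

(iii) For $r_j=r_j(s)$ we have $\mu(Q_j(s,\cdot))=q_j(s)$. Indeed, integration by
parts gives
$$
Q_j(s,\cdot)=q_j(s)\xi-\int_0^s\frac{q_j(s')\,dr_j(s')}{2\sqrt{\xi^2+r_j(s')-r_j(s)}},
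$$
and the integral has no plus part.

(iv) Let $f$ and $r_j$ depend on parameters, and let $d$ be the differential in
the parameters at fixed $\psi$. It equals the differential at fixed $\xi$ plus
$\frac{dr_j}{2\xi}\partial_\xi$. Applying this to $f^\pm$ we get
\begin{equation}\label{split}
(df)^-=d(f^-)+\mu(f)\frac{dr_j}{2\xi},\qquad
\mu(df)=d\mu(f)+\frac14f^+_{\xi\xi\xi}(0)\,dr_j .
\end{equation}

Given a collection and a point $(z,s)$, consider
$$
R(\varphi)=\rho_r(x\cos\varphi+y\sin\varphi)+\frac1{4\pi i}\sum_j\oint_{C_j}
Q_j(s_j,\psi)\cot\frac{\varphi-\Phi_r(\psi)}2\,\Phi_r'(\psi)\,d\psi .
$$
This formula defines a function $R_{\rm out}$ outside the domains $V_j$, and a
function $R_j$ in each $V_j$. They continue across $\partial V_j$, and
\begin{equation}\label{jump}
R_{\rm out}=R_j+Q_j\ \text{ near }\partial V_j,\qquad E_k=R_k'(\varphi_k).
\end{equation}

\begin{lemma}\label{jac}
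Put $S(z,s,\psi)=R_{\rm out}(\Phi_r(\psi))$. At a point $(z,s)$ where all $E_k$
vanish,
$$
dS=\rho_r(\cos\Phi_r\,dx+\sin\Phi_r\,dy)+A',\qquad dE_k=\rho_r\beta_k-\Delta_k\,ds_k,
$$
where the covector $A'$ does not depend on $\psi$, and the $\Delta_k$ are real
numbers.
\end{lemma}

\begin{proof}
Near $C_k$ the function $f=S-Q_k$ has $f^-=0$ and $\mu(f)=\kappa_kE_k$ for all
$(z,s)$. Also $dQ_k=\xi\,dq_k$. By \eqref{split}, $(dS)^-=0$ at the given point.
So $dS$ is an entire periodic function of $\varphi$. By \eqref{asym} it differs
from $\rho_r(\cos\varphi\,dx+\sin\varphi\,dy)$ by a bounded function, hence by a
constant. The second formula in \eqref{split} now gives
$$
\kappa_k\rho_r\beta_k=dq_k+\kappa_k\,dE_k+\tfrac14f^+_{\xi\xi\xi}(0)\,dr_k .
$$
Both $dq_k$ and $dr_k$ are multiples of $ds_k$.
\end{proof}

\begin{lemma}\label{per}
For an admissible collection, the functions $E_k$ are invariant under
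$z\mapsto z+v$, $s_j\mapsto s_j+\ip{n_j}v$ for every $v\in L$.
\end{lemma}

\begin{proof}
We claim that
$$g_j=Q_j(s_j+\ip{n_j}v,\cdot)-Q_j(s_j,\cdot)-\ip\Pi v$$
has $g_j^-=0$ and $\mu(g_j)=0$. The function $\ip\Pi{e_j}$ is holomorphic inside
$C_j$. It is even in $\psi-\psi_j$, since $k_{2j-l}=k_l$ for all $l$. By (ii) it
therefore suffices to treat
$$g(s)=Q_j(s+d_j,\cdot)-Q_j(s,\cdot)-d_j\ip\Pi{n_j}.$$

By (iii) and \eqref{adm}, $\mu(g(s))=0$ for all $s$. The derivative
$\partial_sg$ is a multiple of $\xi$, so $g^-$ does not depend on $s$, by
\eqref{split}. At $s=s_j^0$ we have $\xi=\sqrt2\sin\frac m2(\psi-\psi_j)$, which
is a conformal coordinate inside $C_j$. The function $g(s_j^0)$ is symmetric
under conjugation and continuous up to the segment. The imaginary part of its
upper boundary value is $d_jk_j-d_jk_j=0$. So it is holomorphic inside $C_j$, and
$g^-=0$. This proves the claim.

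Let $\tilde R$ be the function $R$ at the shifted point. By \eqref{jump}, the
functions $\tilde R_{\rm out}-R_{\rm out}-\ip\Pi v$ and $\tilde R_j-R_j+g_j$ fit
together into an entire function of $\varphi$. It is bounded by \eqref{asym} and
\eqref{Pi}, hence constant. Its derivative at $\varphi_k$ is the increment of
$E_k$.
\end{proof}

\noindent\emph{Proof of {\rm(b)}.}
Along a smooth solution $s(z)$, Lemma \ref{jac} gives
$\rho\beta_k=\Delta_k\,ds_k$. So $\Delta_k\ne0$, and the matrix
$\partial E/\partial s=-\operatorname{diag}(\Delta_k)$ is invertible. Hence
$s(z)$ is determined by $s(0)=0$, and is analytic if the curves are.

Let $\psi$ be real and outside the loops. By the same lemma, the restriction of
$d\theta$ to the graph $\varphi=\Phi_{r(z)}(\psi)$ does not depend on $\psi$. It
is periodic; denote it by $-\Omega\,dx\wedge dy$. These graphs are level surfaces
of $F$, and they fill an open set in every fibre. So $\omega\wedge dF=0$, which
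is \eqref{main}.

Suppose that no $r_j$ is constant and that $m$ is not the least degree. By
Section 3, $F=p(F_1)$ for a polynomial $p$ and an integral $F_1$ of lower degree.
At each simple critical point $\varphi_j$ exactly one of $p'(F_1)$ and
$\partial_\varphi F_1$ vanishes, and by connectedness it is the same one for all
$z$. Since $F_1$ has fewer than $2m$ critical points, $p'(F_1)=0$ at some
$\varphi_j$. Then $r_j$ is constant, a contradiction.

\medskip\noindent\emph{Proof of {\rm(c)}.}
The loops $C_j$ can be kept fixed for nearby collections. Then $E$ depends
continuously on the collection, in the $C^1$ topology on compact sets. Since
$\partial E/\partial s$ is invertible, the perturbed equations have a unique
solution near $s(z)$ over a compact fundamental domain. By Lemma \ref{per} the
same is true over $\R^2$. By uniqueness this solution satisfies \eqref{equiv}.
It tends to $s(z)$ in $C^\infty$ when the curves converge in $C^\infty$.

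\medskip\noindent\emph{Proof of {\rm(a)} and of Theorem {\rm\ref{T1}(c)}.}
Take a normalized solution, and let $b_j$ be as in Theorem \ref{T1}. Put
$$
S(z,\psi)=\int_0^z(\theta_\zeta+A),\qquad\zeta=e^{i\psi},
$$
and extend $S$ and $I$ by reflection across the complement of the closed gaps.
Near $C_j$ use the splitting with $r_j=r_j(z)$, and define $q_j(z)=\mu(S)$.

By (i), $(dS)^-=0$ and $\mu(dS)=\kappa_j\rho\beta_j$. We know that $dr_j$ is a
multiple of $\beta_j$. By \eqref{split} so is $dq_j$, and the two do not vanish
together. Thus $(r_j,q_j)$ has rank one, and the $j$-th characteristics are the
components of its fibres.

We have $S(z+v,\cdot)=S(z,\cdot)+\ip Iv$. The function $\ip I{e_j}$ is real on the
gap $K_j$, so it is holomorphic inside $C_j$. It is even by Lemma \ref{refl}.
Hence by (ii)
\begin{equation}\label{shear}
q_j(z+v)=q_j(z)+\ip{n_j}v\,\mu(\ip I{n_j}),\qquad v\in L.
\end{equation}
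So $(r_j,q_j)$ is defined on the cylinder $\R^2/(L\cap\R e_j)$, and the
characteristics are closed subsets of this cylinder.

They are in fact compact. If $r_j$ is not constant, the boundary of $U_\zeta$ for
generic $\zeta\in K_j$ consists of closed characteristics of direction $e_j$,
whose lifts cut the cylinder into compact annuli. If $r_j$ is constant, then
$q_j$ has no critical points. So the constant $\mu(\ip I{n_j})$ in \eqref{shear}
is not zero, and $q_j$ is proper. Thus all characteristics are circles. They are
not contractible, since their direction field has no zeros. This proves
Theorem \ref{T1}(c).

An oriented foliation of $\T$ by circles is a fibration. So the $j$-th
characteristics are the fibres of a submersion $s_j:\R^2\to\R$ satisfying
\eqref{equiv}. Expressing $r_j$ and $q_j$ through $s_j$ gives the curve
$\Gamma_j$.

Let $f=S-Q_j(s_j(z),\cdot)$. Then $\mu(f)=0$ by (iii), $(df)^-=0$, and $f=0$ at
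$z=0$. By \eqref{split}, $f^-=0$ for all $z$. So $S-Q_j$ is holomorphic in $V_j$,
with zero derivative at $\varphi_j$. The functions $S-R_{\rm out}$ and
$S-Q_j-R_j$ fit together into an entire function, which is bounded by
\eqref{asym} and hence constant. Differentiating at $\varphi_k$ gives
$E_k(z,s(z))=0$.

To check admissibility, take $z$ with $s_j(z)=s_j^0$ and $v\in L$ with
$\ip{n_j}v=d_j$. By what was just proved,
$\ip Iv-Q_j(s_j^0+d_j,\cdot)+Q_j(s_j^0,\cdot)$ is holomorphic inside $C_j$ and
real on the real axis. Hence
$$\Im I=k_j(\cos m(\psi-\psi_j))\,n_j\quad\text{on }K_j .$$
Off the gaps $\Im I=0$. By \eqref{pole} and the Schwarz formula, $I-\Pi$ is
constant. Now \eqref{shear} is the second relation in \eqref{adm}. The first one
follows from Lemma \ref{refl} with $e=e_{j+1}$, since
$\ip{n_{j+2}}{e_{j+1}}=-\ip{n_j}{e_{j+1}}\ne0$.

Finally, take any regular collection which gives our solution. By Lemma
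\ref{jac} the fibres of its functions $s_j(z)$ are the characteristics, and its
function $S$ differs from ours by a term independent of $\psi$. By \eqref{jump}
and (iii), its $q_j(s_j(z))$ equals $\mu(S)$. So it is a reparametrization of
$\Gamma$. Theorem \ref{T2} is proved.

\medskip\noindent\emph{All five degrees occur.}
For $m=1$ we have Example 1. Take $L$ square for $m=2,4$ and hexagonal for
$m=3,6$. The collection $r_j\equiv1$, $q_j=2s/m$ is admissible and regular,
because $T_j(1)=2/m$ and $E_k=\sqrt2(\ip{n_k}z-s_k)$.

Let $\chi\ge0$, $\chi\not\equiv0$, be smooth and $1$-periodic. Let it vanish
near $0$, on a maximal interval which is not symmetric about $0$. Put
$r_j(s)=1-t\chi(s/d_j)$, and $q_j(s)=\tau s$ for $0\le s\le d_j$. With $s_j^0=0$,
the functions $k_j$ and $T_j$ do not depend on $j$. We have
$T_j=T^0+\tau T^t$, where $T^0(1)=2/m$, and $T^t\to0$ with all derivatives as
$t\to+0$. For small $t$ solve $\tau=T_j(1)$ for $\tau$, and extend $q_j$ by
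\eqref{adm}. The extension is smooth because $\chi$ vanishes near $0$. By
Theorem \ref{T2} we get a solution of least degree $m$.

If $\Omega$ were zero, $F(\varphi+\pi)$ would be an integral. It would be an
affine function of $F$ with the same range, hence equal to $(-1)^mF$. Then
$r_{j+m}(z)=r_j(z)$ and $q_{j+m}(z)=-q_j(z)$. So the curve
$\Gamma_{j+m}=\Gamma_j$ would be symmetric under $q\mapsto-q$, contrary to the
choice of $\chi$. Theorem \ref{T1} is proved.

\section{\large Quadratic integrals of magnetic flows}

For $m=2$ the relations \eqref{adm} become elementary.

\begin{lemma}\label{two}
For $m=2$ a collection is admissible if and only if
$$
q_j(s+d_j)=q_j(s)+d_j,\qquad
\int_0^{d_j}h(r_j)\,dq_j=\int_0^{d_j}h(r_{j+2})\,dq_{j+2}
$$
for all $j$ and all continuous functions $h$.
\end{lemma}

\begin{proof}
Suppose that $k_{j+2}=k_j$ for all $j$. Since $n_j=e_{j+1}$, the function
$\ip\Pi{n_j}$ is even about $\psi_{j+1}$, and is holomorphic off the $j$-th and
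$(j+2)$-th segments. So it is a holomorphic function of
$u=\sqrt2\sin(\psi-\psi_j)$ outside one segment, equal to $u+O(1)$ at infinity.
As $\xi_j(c,\psi)=\sqrt{u^2+c-1}$, the residue at infinity gives $T_j\equiv1$.

When $dq_j$ is periodic, $k_j$ is the Abel transform of the signed measure
$(r_j)_*dq_j/d_j$, and determines it on $(-1,1)$. Under the first condition of
the lemma this measure has total mass one. So $k_{j+2}=k_j$ is then equivalent
to the second condition.
\end{proof}

\noindent\emph{Proof of Theorem {\rm\ref{T3}}.}
Consider the collection
$$
\Gamma_0=(Y_+(s),s),\quad\Gamma_1=(X_-(-s),s),\quad
\Gamma_2=(Y_-(-s),s),\quad\Gamma_3=(X_+(s),s).
$$
It is admissible by Lemma \ref{two}. In Example 2 we have $r_0=r_2=\Lambda_2$,
$r_1=r_3=\Lambda_1$ and
$$
S=\pm\int_0^x\sqrt{\Lambda_1+\cos2\psi}\,dx\pm\int_0^y\sqrt{\Lambda_2-\cos2\psi}\,dy .
$$
By (ii) and (iii), $q_j=\ip{n_j}z$. So the Liouville metric corresponds to
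$X_\pm=\Lambda_1$, $Y_\pm=\Lambda_2$. Theorem \ref{T2} now gives the existence of
the deformed solution, and identifies it when $X_+=X_-$ and $Y_+=Y_-$.

Conversely, take a solution $C^1$-close to the initial one. None of its $r_j$ is
constant, so its least degree is two, by the argument used for Theorem
\ref{T2}(b). Some level curve of $r_0$ is close to a horizontal circle, so by
Theorem \ref{T1}(c) no rotation is needed to normalize it. Its functions
$q_j=\mu(S)$ are $C^1$-close to $\ip{n_j}z$. Hence we may take $s_j=q_j$, and its
curves are graphs of the stated kind.

It remains to decide when the deformation is trivial. Write
$$4F=2\Lambda\cos2\varphi+2\rho(f\cos\varphi-g\sin\varphi)+u_0 .$$
As in \cite{ABM}, equation \eqref{main} becomes $4\Omega=g_x-f_y$ together with
$$
f_x+g_y=0,\quad(f\Lambda)_x=(g\Lambda)_y,\quad
(u_0+2\Lambda)_x=-2g\Omega,\quad(u_0-2\Lambda)_y=-2f\Omega .
$$
These imply $8\Lambda_{xy}=(fg)_{xx}+(fg)_{yy}$. If $f=g=0$, the solution is that
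of Example 2, and $X_+=X_-$, $Y_+=Y_-$ by the uniqueness of the collection. So it
suffices to show that $f=g=0$ if $\Omega\equiv0$ or if the metric is Liouville.

Since $\Lambda$ is close to $\Lambda_1+\Lambda_2$, its Fourier spectrum contains
non-zero points of both axes. So if $f$ and $g$ are constant, the equation
$f\Lambda_x=g\Lambda_y$ forces $f=g=0$. This settles the case $\Omega\equiv0$, in
which $f-ig$ is holomorphic.

Suppose that the metric is Liouville. Then the spectrum of $\Lambda$ lies on two
perpendicular lines, which must be the axes. So $\Lambda=X(x)+Y(y)$ with
non-constant $X$ and $Y$, and $fg$ is a constant $c$; compare \cite[\S4]{ABM}.

If $c\ne0$, then $f^2f_x=cf_y$. So $f$ is constant along straight lines of slope
$-c/f^2$. Lines carrying different values cannot cross, so $f$ and $g$ are
non-zero constants, which we have excluded. If $c=0$, then on the open set
$\{f\ne0\}$ we have $g=0$, and hence $f_x=0$ and $X'=0$. This set is then a union
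of horizontal lines, so it is empty because $X$ is not constant. In the same way
$g=0$. Theorem \ref{T3} is proved.

\renewcommand{\refname}{\large References}
\end{document}
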